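\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsthm,stmaryrd,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\tL}{\tilde L}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}

\title[Regularization of It\^o SDEs through additive noise]{Regularization of It\^o SDEs with measurable and degenerate diffusion through additive noise}
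\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an additive perturbation restores existence and uniqueness in law for It\^o SDEs whose diffusion coefficient is neither continuous nor elliptic. If the perturbation is a fractional Brownian motion of Hurst parameter $\delta<1/2$, this holds for all bounded measurable coefficients, and for unbounded diffusion coefficients of subcritical integrability. In dimension $d\geq 3$ it fails for every $\delta\geq 1/2$. We also give analytic conditions under which a deterministic path has the same effect. In particular, almost every continuous path makes all autonomous SDEs with bounded measurable coefficients well posed at once. This treats the Brownian case of a problem raised by Galeati and Harang \cite{GH}. The main tools are a sewing argument in total variation and a Sobolev estimate for degenerate parabolic equations which involves only the time integrals of the coefficients.
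\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the It\^o equation
\begin{equation}\label{eq:sde}
X_t=x_0+\int_0^t b(s,X_s)\dd s+\int_0^t\sigma(s,X_s)\dd B_s+w_t,\qquad t\in[0,T],
\end{equation}
in $\RR^d$, where $B$ is an $m$-dimensional Brownian motion and $w$ is a continuous perturbation, either deterministic or independent of $B$. We ask whether $w$ can repair an equation which is ill posed because of its \emph{diffusion} coefficient. Throughout, $a:=\sigma\sigma^{\top}$.

For $w\equiv 0$ the limits of the theory are well known. If $a$ is bounded and uniformly elliptic and $b$ is bounded, weak solutions exist \cite{Krylov}. They are unique in law if $a$ is also continuous \cite{SV}, or of vanishing mean oscillation in space \cite{KrylovVMO}. Some such condition is needed: Nadirashvili \cite{Nad} constructed, for $d\geq3$, a measurable uniformly elliptic $a$ for which uniqueness fails, see also \cite{Safonov}. Without ellipticity the general uniqueness theorem asks for two bounded derivatives of $a$, see \cite{OR,SV}, and counterexamples appear already for $d=1$. Starting from the origin, the equation with $\sigma(x)=|x|^\alpha\wedge1$, $\alpha\in(0,1/2)$, has infinitely many solutions in law \cite{Girsanov}, and the one with $\sigma=\one_{\{0\}}$ has none.

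Most work on regularisation by noise deals with singular drifts. We refer to \cite{Flandoli,Davie} for Brownian noise, to \cite{CG,Le,GalGer,BM,BLM} for fractional Brownian motion (fBm), and to \cite{GG1,GG2,HP} for deterministic perturbations. Galeati and Harang \cite{GH} extended the subject to singular diffusion coefficients, for equations in which $B$ is replaced by an fBm $\beta$ of parameter $H>1/2$. They showed that the field $\Gamma^w_t\sigma(x)=\int_0^t\sigma(x+w_r)\dd\beta_r$ inherits the spatial smoothness of the \emph{averaged field} $T^w\sigma$ of Catellier and Gubinelli \cite{CG}, where
\[
T^w_tc(x):=\int_0^tc(r,x+w_r)\dd r ,
\]
and they left the range $H\leq1/2$ as an open problem. For $H=1/2$, Bechtold and Hofmanov\'a \cite{BH} proved weak existence under an integrability condition on $\sigma$, when $w$ is an fBm path of sufficiently small Hurst parameter; see \cite{BHa} for SPDEs. We are not aware of any general uniqueness theorem for measurable $\sigma$ in this setting.\\

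The mechanism of \cite{GH} is absent in the Brownian case. By It\^o's isometry,
\begin{equation}\label{eq:nogo}
\EE\Big\|\int_0^t\sigma(\cdot+w_r)\dd B_r\Big\|_{H^s}^2=t\,\|\sigma\|_{H^s}^2
\end{equation}
for every path $w$, so $\Gamma^w\sigma$ is no smoother than $\sigma$. What $w$ does regularise is the covariance. Indeed $\theta:=X-w$ has generator
\[
\cL_t=\tfrac12\,a(t,x+w_t):\nabla^2+b(t,x+w_t)\cdot\nabla,
\]
and the time integrals of the coefficients of $\cL$ are $T^wa$ and $T^wb$. This suggests looking for uniqueness in law.

The difficulty is that the averaging now takes place in the principal part of the operator. There is no Young flow of characteristics, each iteration of the equation costs two derivatives, and for degenerate $a$ there is no parabolic smoothing to recover them. We overcome this in two ways. For an fBm perturbation, we expand the law of the solution to a high but finite order over a short interval. The error is measured in total variation, where it cannot be amplified later, and so the local errors can simply be summed. For a deterministic perturbation, we estimate the Kolmogorov equation in Sobolev spaces by means of a weighted energy. The weight solves an auxiliary fourth order Young equation and absorbs the oscillations of the coefficients.

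\subsection{Main results}

We write $\tL^p$ for the space of functions which are uniformly locally in $L^p(\RR^d)$; it contains $L^p+L^\infty$. The notions of solution are recalled in Section~\ref{sec:concepts}. Weak solutions are those of classical It\^o calculus, and no a priori estimate is imposed on them.

\begin{thm}\label{thm:fbm}
Let $w=W$ be an fBm of parameter $\delta\in(0,1/2)$. Let $b,\sigma$ be Borel functions with $|b|+|\sigma|^2\in L^q([0,T];\tL^p)$, where $p,q\in(1,\infty]$ satisfy
\begin{equation}\label{eq:subcritical}
\kappa:=1-2\delta-\frac{\delta d}{p}-\frac1q>0 .
\end{equation}
Then for every $x_0\in\RR^d$ equation \eqref{eq:sde} has a weak solution, and the law of $(X,B,W)$ is unique. In particular this holds for all bounded Borel $b$ and $\sigma$.
\end{thm}

By dilating space, $W$ can be replaced by $\eps W$ for any $\eps>0$. Condition \eqref{eq:subcritical} is the subcriticality condition for the diffusion term: the scaling $X_t\mapsto\lambda^{-\delta}X_{\lambda t}$ preserves the law of $W$ and multiplies $\|a\|_{L^q_tL^p_x}$ by $\lambda^\kappa$. We have not tried to optimise the assumption on the drift. The range of $\delta$ is exact.

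\begin{thm}\label{thm:sharp}
Let $w=W$ be an fBm of parameter $\delta$, where either $\delta\in(1/2,1)$ and $d\geq2$, or $\delta=1/2$ and $d\geq3$. Then uniqueness in law fails for $b=0$, some bounded Borel $\sigma$ and some $x_0$.
\end{thm}

We turn to deterministic $w$. The next statement is the Brownian counterpart of \cite[Theorem 1]{GH}. As there, the coefficients need not be functions; the equation is then read as a martingale problem written with nonlinear Young integrals.

\begin{thm}\label{thm:degenerate}
Let $w$ be a continuous path, $b$ a distribution, and $a$ a Radon measure on $\RR^d$ with values in the nonnegative symmetric matrices. Suppose that
\begin{equation}\label{eq:cond-deg}
T^wa,\ T^wb\in C^\gamma_tC^n_b\quad\text{for some }\gamma\in(3/4,1)\text{ and some integer }n>3+d/2 .
\end{equation}
Then the averaged martingale problem for $(T^wa,T^wb)$ has a solution from every initial time and point, and its law is unique. The solutions form a Markov process whose transition operators satisfy $\|P_{s,t}f\|_{H^{n-1}}\leq C\|f\|_{H^{n-1}}$ for $f\in C_c^\infty$.
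\end{thm}

Recall from \cite{CG} that $w$ is \emph{$\rho$-irregular} if $|\int_s^te^{i\xi\cdot w_r}\dd r|\lesssim(1+|\xi|)^{-\rho}|t-s|^{\gamma}$ for some $\gamma>1/2$. One such path regularises all autonomous It\^o equations simultaneously.

\begin{cor}\label{cor:universal}
Let $w$ be continuous and $\rho$-irregular for some $\rho>3d+8$. Then for all time-independent Borel $b,\sigma$ with $|b|+|\sigma|^2\in\tL^1$ and all $x_0$, equation \eqref{eq:sde} has a weak solution, and the law of $X$ is unique. The assumption holds for almost every continuous path in the sense of prevalence, and for almost every path of an fBm with $\delta<1/(6d+16)$.
\end{cor}

\begin{proof}
Interpolation with the trivial bound $|t-s|$ gives $|\int_s^te^{i\xi\cdot w_r}\dd r|\lesssim(1+|\xi|)^{-\rho/2}|t-s|^{\gamma}$ for some $\gamma\in(3/4,1)$. Let $n=\lfloor d/2\rfloor+4$, so that $\rho/2>n+d$. By Fourier inversion $w$ has a local time in $C^\gamma_tC^n_b$. The first claim now follows from Theorem~\ref{thm:degenerate} and Lemma~\ref{lem:identify} below. Almost every continuous path is $\rho$-irregular for all $\rho$ by \cite{GG2}, and fBm is almost surely $\rho$-irregular for all $\rho<1/(2\delta)$ by \cite{CG}.
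\end{proof}

For elliptic $a$, a much weaker and dimension-free condition suffices.

\begin{thm}\label{thm:elliptic}
Let $b,\sigma$ be bounded Borel functions on $[0,T]\times\RR^d$ with $a$ uniformly elliptic. Let $w$ be a continuous path such that
\begin{equation}\label{eq:cond-ell}
T^wa\in C^\gamma_tC^\eta_{x,loc}\quad\text{for some }\gamma,\eta\in(0,1)\text{ with }\gamma+\eta/2>1 .
\end{equation}
Then for every $x_0$ equation \eqref{eq:sde} has a weak solution, and the law of $X$ is unique. For any given $\sigma$, condition \eqref{eq:cond-ell} holds for almost every path of an fBm with $\delta<1/2$.
\end{thm}

Thus Nadirashvili's example becomes well posed along almost every fBm path rougher than Brownian motion. Finally, none of these statements can be upgraded to strong wellposedness.

\begin{prop}\label{prop:nostrong}
Let $d=1$ and $b=0$. There are $m$ and a H\"older continuous $\sigma:\RR\to\RR^{1\times m}$ with $a\equiv1$ such that, for every continuous $w$, equation \eqref{eq:sde} has no solution adapted to $B$. If $w=W$ is an fBm, it has no solution adapted to $(B,W)$.
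\end{prop}

Several ingredients of the proofs have precedents. Gaussian integration by parts in iterated time integrals was used for singular drifts in \cite{Davie,BNP}. The summation of local errors is Lindeberg's replacement argument, in the spirit of the non-commutative sewing lemma \cite{FPM}. The energy estimate combines the idea of a modified energy, as in \cite{HITW}, with the Young convolutions of \cite{GLT}. For first order operators with coefficients rough in time, energy estimates were developed in \cite{BG}.

\subsection{Outline of the paper}
Section~\ref{sec:prelim} contains the definitions and the facts about fBm that we need. Section~\ref{sec:pde} proves three estimates for Kolmogorov equations, one for each of Theorems~\ref{thm:degenerate}, \ref{thm:elliptic} and \ref{thm:fbm}. These theorems are deduced in Section~\ref{sec:sde}. Theorem~\ref{thm:sharp} and Proposition~\ref{prop:nostrong} are proved in Section~\ref{sec:counter}, and Section~\ref{sec:conclusion} lists what remains open.

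\subsection{Notation}
\begin{itemize}
\item Increments are written $F_{s,t}=F_t-F_s$. For a Banach space $E$, the space $C^\gamma_tE$ carries the seminorm $\llbracket F\rrbracket_{\gamma,E}=\sup_{s<t}\|F_{s,t}\|_E/|t-s|^\gamma$.
\item $C^n_b$ consists of the functions on $\RR^d$ with bounded continuous derivatives up to order $n$. The norm of the H\"older space $C^\alpha_x$ is $\|\cdot\|_\alpha$, and $H^k$ is the $L^2$-based Sobolev space.
\item $\|f\|_{\tL^p}=\sup_{y}\|f\|_{L^p(y+[0,1]^d)}$.
\item $(\rho^\eps)$ is a family of nonnegative compactly supported mollifiers on $\RR^d$.
\item $T^w_tc$ is regarded as a distribution in $x$. Regularity assumptions refer to its continuous representative.
\item $\EE_s$ is conditional expectation given $\cF_s$. Constants hidden in $\lesssim$ never depend on the mollification parameter $\eps$.
\end{itemize}

\section{Preliminaries on averaging and fractional Brownian motion}\label{sec:prelim}

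\subsection{Concepts of solution}\label{sec:concepts}

An fBm can be written as $W_t=\int_0^tK_\delta(t,s)\dd Z_s$, where $Z$ is a Brownian motion, in such a way that $W$ and $Z$ span the same Gaussian space on every interval $[0,t]$; see \cite[Chapter 5]{Nualart}.

\begin{defn}
A \emph{weak solution} of \eqref{eq:sde} consists of a filtered probability space, an $(\cF_t)$-Brownian motion $B$ and a continuous adapted process $X$, such that almost surely $\int_0^T(|b|+|\sigma|^2)(t,X_t)\dd t<\infty$ and \eqref{eq:sde} holds. When $w=W$ is an fBm, we require that $(B,Z)$ is an $(\cF_t)$-Brownian motion in $\RR^{m+d}$.
\end{defn}

In the fBm case, $B$ is also a Brownian motion for the larger filtration $\cG_t$ generated by $\cF_t$ and the whole path of $W$. We may therefore apply It\^o's formula to $U(r,\theta_r)$, with $\theta=X-W$, even when the smooth field $U$ depends on the future of $W$.

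Let $\gamma>3/4$, $F\in C^\gamma_tC^1_b$, and let $\theta$ be a continuous path of finite $3$-variation. For $s<u<t$ we have $|F_{u,t}(\theta_u)-F_{u,t}(\theta_s)|\lesssim|t-s|^\gamma|\theta_{s,u}|^{3/4}$, and $\gamma+1/4>1$. By the sewing lemma, the sums $\sum F_{u,v}(\theta_u)$ converge to the nonlinear Young integral of \cite{CG}, and
\begin{equation}\label{eq:young}
\Big|\int_s^tF(\dd r,\theta_r)\Big|\lesssim\llbracket F\rrbracket_{\gamma,C^1_b}\,|t-s|^\gamma\big(1+\|\theta\|_{3\text{-var}}^{3/4}\big).
\end{equation}
If $\partial_tF$ is continuous, the integral equals $\int_s^t\partial_tF(r,\theta_r)\dd r$. The time mollifications of $F$ converge to $F$ in $C^{\gamma'}_tC^1_b$ for $\gamma'\in(3/4,\gamma)$. Hence \eqref{eq:young} also shows that the integral is continuous in $\theta$ under uniform convergence with bounded $3$-variation.

\begin{defn}
Let $A,V\in C^\gamma_tC^1_b$ take values in the symmetric matrices and in $\RR^d$ respectively, with $\gamma>3/4$. A continuous adapted process $\theta$ with paths of finite $3$-variation solves the \emph{averaged martingale problem} for $(A,V)$ from $(s,x)$ if
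\[
M_t:=\theta_t-x-\int_s^tV(\dd r,\theta_r),\qquad t\in[s,T],
\]
is a local martingale with $M_s=0$ and $\langle M\rangle_t=\int_s^tA(\dd r,\theta_r)$.
\end{defn}

\begin{lem}\label{lem:identify}
Let $w$ be continuous with local time $L^w\in C^\gamma_tC^n_b$, where $\gamma>3/4$ and $n\geq1$. Let $b,\sigma$ be as in Corollary~\ref{cor:universal}. Then $T^wa,T^wb\in C^\gamma_tC^n_b$. The laws of $X-w$, for weak solutions $X$ of \eqref{eq:sde}, are exactly the laws of the solutions of the averaged martingale problem for $(T^wa,T^wb)$ from $(0,x_0)$.
\end{lem}

\begin{proof}
We have $T^w_{s,t}c(x)=\int c(y)L^w_{s,t}(y-x)\dd y$, and $L^w_{s,t}$ is supported in the compact set $w([0,T])$. Thus $\llbracket T^wc\rrbracket_{\gamma,C^n_b}\lesssim\|c\|_{\tL^1}$. For continuous $\theta$ of finite $3$-variation and $c\in C_c^\infty$,
\begin{equation}\label{eq:identify}
\int_0^tc(\theta_r+w_r)\dd r=\int_0^tT^wc(\dd r,\theta_r).
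\end{equation}
By \eqref{eq:young}, the occupation measure of $\theta+w$ therefore has a bounded density. Both sides of \eqref{eq:identify} depend only on the restriction of $c$ to a ball and are continuous in the $L^1$ norm. So \eqref{eq:identify} holds for every Borel $c\in\tL^1$, with an absolutely convergent left hand side. Continuous semimartingales have finite $3$-variation \cite[Chapter 14]{FV}, so every weak solution solves the averaged problem. The converse follows from \eqref{eq:identify} and the representation of $M$ as an integral $\int\sigma(X)\dd B$ on an extended probability space.
\end{proof}

\subsection{Integration by parts along fractional Brownian motion}

For $0\leq u<v\leq T$, let $h_{u,v}$ be the continuous function equal to $0$ on $[0,u]$, equal to $1$ on $[v,T]$, and affine in between.

\begin{lem}\label{lem:ramp}
There is $\varphi_{u,v}\in L^2(0,T)$, vanishing on $[0,u]$, such that $\|\varphi_{u,v}\|_{L^2}\lesssim(v-u)^{-\delta}$ and $\int_0^tK_\delta(t,s)\varphi_{u,v}(s)\dd s=h_{u,v}(t)$ for all $t\in[0,T]$.
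\end{lem}

\begin{proof}
Take $d=1$ and write $h=h_{u,v}$. For step functions $\psi$ supported in $[0,T]$, the spectral representation of fBm gives $\EE(\int\psi\dd W)^2=c_\delta\int|\hat\psi(\lambda)|^2|\lambda|^{1-2\delta}\dd\lambda$. Since $|\widehat{h'}(\lambda)|\lesssim1\wedge((v-u)|\lambda|)^{-1}$, the Cauchy--Schwarz inequality yields
\[
\Big|\int\psi h'\Big|^2\lesssim\EE\Big(\int\psi\dd W\Big)^2\int|\widehat{h'}(\lambda)|^2|\lambda|^{2\delta-1}\dd\lambda\lesssim(v-u)^{-2\delta}\,\EE\Big(\int\psi\dd W\Big)^2 .
\]
By the Riesz theorem there is $\xi=\int_0^T\varphi\dd Z$ with $\|\varphi\|_{L^2}\lesssim(v-u)^{-\delta}$ and $\EE[\xi W_t]=h(t)$. It is orthogonal to $W|_{[0,u]}$, hence to $Z|_{[0,u]}$, and so $\varphi=0$ on $[0,u]$.
\end{proof}

Taking $t=v$ shows that $\int_u^vK_\delta(v,s)^2\dd s\gtrsim(v-u)^{2\delta}$. This integral is the conditional variance of each component of $W_v$ given $\cF_u$. The usual heat kernel bounds then give, for $\cF_u$-measurable $y$, $p\in[1,\infty]$ and $f\in C_b^\infty$,
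\begin{equation}\label{eq:heat}
|\EE_u\,\partial^\alpha f(y+W_v)|\lesssim(v-u)^{-\delta|\alpha|-\mu}\|f\|_{\tL^p},\qquad\mu:=\delta d/p .
\end{equation}
For $\alpha=0$ this holds for every Borel $f\in\tL^p$.

Call a Borel map $\Phi:C([t,T];\RR^d)\to[-1,1]$ \emph{admissible at time $t$} if $x\mapsto\Phi(x+z)$ is smooth, with each derivative bounded uniformly in the path $z$. Set $\Phi^W(x):=\Phi(x+W|_{[t,T]})$. The point of the next estimate is that it does not depend on the derivatives of $\Phi$.

\begin{lem}\label{lem:ibp}
Let $p\in(1,\infty)$, $j\geq0$ and $r=t_0<t_1<\dots<t_{j+1}=t$. Let $\Phi$ be admissible at time $t$, let $c_1,\dots,c_j\in C_b^\infty$, and put $\tilde c_i=c_i(\cdot+W_{t_i})$. For multi-indices with $|\alpha_i|\leq2$ and $\cF_r$-measurable $y$,
\[
\Big|\EE_r\,\partial^{\alpha_0}\Big(\tilde c_1\,\partial^{\alpha_1}\big(\tilde c_2\cdots\tilde c_j\,\partial^{\alpha_j}\Phi^W\big)\Big)(y)\Big|\lesssim_j(t-t_j)^{-2\delta}\prod_{i=1}^j(t_i-t_{i-1})^{-2\delta-\mu}\|c_i\|_{\tL^p}.
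\]
\end{lem}

\begin{proof}
For $z=(z_0,\dots,z_j)\in(\RR^d)^{j+1}$ let
\[
\Psi(z)=\Phi^W(y+z_0+\dots+z_j)\prod_{i=1}^j\tilde c_i(y+z_0+\dots+z_{i-1}).
\]
The quantity to be estimated is $\partial_{z_0}^{\alpha_0}\cdots\partial_{z_j}^{\alpha_j}\EE_r\Psi(z)$ at $z=0$. The variable $\Psi(z)$ is obtained from $\Psi(0)$ by replacing $W$ with $W+\sum_iz_ih_{t_i,t_{i+1}}$. By Lemma~\ref{lem:ramp}, this is a Cameron--Martin shift of the increments of $Z$ after time $r$. With $\xi_i=\int_r^T\varphi_{t_i,t_{i+1}}\dd Z$ we obtain
\[
\EE_r\Psi(z)=\EE_r\Big[\Psi(0)\exp\Big(\sum_iz_i\cdot\xi_i-\frac12\operatorname{Var}\sum_iz_i\cdot\xi_i\Big)\Big].
\]
The derivative at $z=0$ is thus $\EE_r[\Psi(0)\,\Xi]$, where $\Xi$ is independent of $\cF_r$. The Gaussian vectors $(t_{i+1}-t_i)^\delta\xi_i$ have bounded covariances, and $\Xi$ is $\prod_i(t_{i+1}-t_i)^{-\delta|\alpha_i|}$ times a polynomial in them with bounded degree and coefficients. Hence $\|\Xi\|_{L^{p'}(\Omega)}\lesssim\prod_{i=0}^j(t_{i+1}-t_i)^{-2\delta}$, where $p'$ is the conjugate exponent.

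Conditioning successively on $\cF_{t_{j-1}},\dots,\cF_{t_0}$ and applying \eqref{eq:heat} to $|c_i|^p\in\tL^1$ gives
\[
\EE_r|\Psi(0)|^p\lesssim\prod_{i=1}^j(t_i-t_{i-1})^{-\delta d}\|c_i\|_{\tL^p}^p .
\]
H\"older's inequality concludes the proof.
\end{proof}

\section{Kolmogorov equations with averaged coefficients}\label{sec:pde}

In Sections~\ref{sec:deg} and \ref{sec:ell} the shift by $w$ is absorbed into the coefficients. We write
\[
\cL_t=\tfrac12a(t,x):\nabla^2+b(t,x)\cdot\nabla,\qquad A_t=\int_0^ta_r\dd r,\qquad V_t=\int_0^tb_r\dd r .
\]
The estimates are stated forward in time. Their hypotheses are invariant under time reversal, so they apply equally to backward equations.

\subsection{Degenerate coefficients}\label{sec:deg}

Oleinik's Sobolev estimates for degenerate equations \cite{OR} require bounds on the derivatives of $a_t$ and $b_t$. We show that bounds on the derivatives of their time integrals are enough.

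\begin{thm}\label{thm:energy}
Let $\gamma\in(3/4,1)$ and $k\geq2$. Let $a,b\in C([0,T];C^N_b)$ for all $N$, with $a$ symmetric and nonnegative, and suppose that $\llbracket A\rrbracket_{\gamma,C^{k+1}_b}+\llbracket V\rrbracket_{\gamma,C^{k+1}_b}\leq K$. If $u\in C^1([0,T];H^N)$ for all $N$ and $\partial_tu=\cL_tu$, then
\[
\sup_{t\leq T}\|u_t\|_{H^k}\leq C(d,k,\gamma,T,K)\,\|u_0\|_{H^k}.
\]
\end{thm}

Let $v=(\partial^\alpha u)_{|\alpha|\leq k}$. We first show that the derivative of a weighted energy is a term with a sign, plus a term which is \emph{linear} in $(a,b)$ and loses no derivative of $u$.

\begin{lem}\label{lem:identity}
There is a linear differential operator $\cA_t=\sum_{|\lambda|\leq2}c_\lambda(t,x)\partial^\lambda$ acting on fields of symmetric matrices, with the following properties. The entries of $c_\lambda$ are universal linear combinations of the derivatives of $a$ and $b$ of order at most $k$. For every symmetric $G$ belonging to $C^1([0,T];C^N_b)$ for all $N$,
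\begin{equation}\label{eq:identity}
\frac{\dd}{\dd t}\int\langle Gv,v\rangle=-\sum_{i,j}\int a^{ij}\langle G\partial_iv,\partial_jv\rangle+\int\big\langle(\partial_tG+\cA_tG)v,v\big\rangle .
\end{equation}
\end{lem}

\begin{proof}
By the Leibniz rule,
\[
\partial_tv_\alpha=\tfrac12a:\nabla^2v_\alpha+\sum_{|\beta|=k+1}p_{\alpha\beta}\,\partial^\beta u+\sum_{|\beta|\leq k}q_{\alpha\beta}\,v_\beta .
\]
Here $p_{\alpha\beta}$ is linear in $(\nabla a,b)$, and $q_{\alpha\beta}$ is linear in the derivatives of $(a,b)$ of order at most $k$. Insert this into $2\int\langle Gv,\partial_tv\rangle$. The terms with $q$ already have the required form. For the principal part, with summation over $i$ and $j$,
\[
\int a^{ij}\langle Gv,\partial_{ij}v\rangle=-\int a^{ij}\langle G\partial_iv,\partial_jv\rangle+\frac12\int\big\langle\partial_{ij}(a^{ij}G)v,v\big\rangle .
\]

It remains to treat integrals $\int f\,\partial^\alpha u\,\partial^\beta u$ with $|\alpha|\leq k$ and $|\beta|=k+1$, where $f$ is the product of an entry of $G$ and one of the coefficients $p$. Call an expression \emph{good} if it is a universal linear combination of terms $\int\partial^\lambda f\,v_{\alpha'}v_{\beta'}$ with $|\lambda|\leq1$. If $|\alpha|<k$, one integration by parts shows that the integral is good.

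If $|\alpha|=k$, list the $2k+1$ derivatives as $D_l$, $l\in\mathbb Z/(2k+1)\mathbb Z$, and set
\[
I_l=\int f\,(D_{l+1}\cdots D_{l+k}u)\,(D_{l+k+1}\cdots D_{l+2k+1}u),
\]
the order being chosen so that our integral is $I_0$. Integrating $D_{l+k+1}$ by parts shows that $I_l+I_{l+k+1}$ is good. Since $2k+1$ is odd,
\[
2I_0=\sum_{i=0}^{2k}(-1)^i\big(I_{i(k+1)}+I_{(i+1)(k+1)}\big)
\]
is good as well. Collecting all terms and symmetrising the resulting matrix defines $\cA_tG$.
\end{proof}

The system $\partial_tG+\cA_tG=0$ is in general ill posed. However, it is enough to solve it up to a bounded error, and we let this error be a bi-Laplacian.

\begin{lem}\label{lem:corrector}
There is $T_0>0$, depending only on $d,k,\gamma,K$, such that the solution of
\begin{equation}\label{eq:corrector}
\partial_tG+\cA_tG=-\Delta^2G,\qquad G_0=I,
\end{equation}
satisfies $\|G_t-I\|_{C^4_b}\leq1/2$ for $t\leq T_0\wedge T$. Here matrices carry the operator norm.
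\end{lem}

\begin{proof}
Take $T_0\leq1$. The kernel of $S_t=e^{-t\Delta^2}$ is a Schwartz function of integral one, dilated to scale $t^{1/4}$. Hence, for $t\leq1$,
\begin{equation}\label{eq:semigroup}
\|S_tf\|_{C^{i+j}_b}\lesssim t^{-j/4}\|f\|_{C^i_b},\qquad\|S_tf-f\|_{C^3_b}\lesssim t^{1/4}\|f\|_{C^4_b}.
\end{equation}
As $\cA$ has order two and smooth coefficients, Picard iteration gives a solution of \eqref{eq:corrector} in $C^1([0,T];C^N_b)$ for every $N$. It satisfies $G_t-I=-J_{0,t}$, where
\[
J_{s,t}=\int_s^tS_{t-r}\dd Y_r,\qquad Y_t=\int_0^t\cA_rG_r\dd r .
\]
Working on $[0,T_0\wedge T]$, let $Q=\sup_t\|G_t-I\|_{C^4_b}+\llbracket G\rrbracket_{1/4,C^3_b}$, which is finite.

The primitives of the $c_\lambda$ are bounded in $C^\gamma_tC^1_b$ by a multiple of $K$. Since $\gamma+1/4>1$, Young's estimate in the Banach algebra $C^1_b$ gives
\[
y:=\llbracket Y\rrbracket_{\gamma,C^1_b}\lesssim K(1+Q).
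\]
Integrating by parts in time,
\[
J_{s,t}=S_{t-s}Y_{s,t}+\int_s^t\Delta^2S_{t-r}Y_{r,t}\dd r .
\]
By \eqref{eq:semigroup} and $\gamma>3/4$, it follows that $\|J_{s,t}\|_{C^{1+j}_b}\lesssim y\,|t-s|^{\gamma-j/4}$ for $j\leq3$.

The case $j=3$ gives $\|G_t-I\|_{C^4_b}\lesssim y\,T_0^{\gamma-3/4}$. Next, $G_{s,t}=(S_{t-s}-1)(G_s-I)-J_{s,t}$. So \eqref{eq:semigroup} and the case $j=2$ give $\|G_{s,t}\|_{C^3_b}\lesssim y\,T_0^{\gamma-3/4}|t-s|^{1/4}$. Altogether $Q\lesssim KT_0^{\gamma-3/4}(1+Q)$, and hence $Q\leq1/2$ for small $T_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
Use the weight of Lemma~\ref{lem:corrector} in \eqref{eq:identity}. Up to time $T_0$ we have $I/2\leq G\leq3I/2$, so $\int\langle Gv,v\rangle$ is comparable to $\|u\|_{H^k}^2$. The first term on the right of \eqref{eq:identity} is nonpositive, because $a\otimes G\geq0$. The second equals $-\int\langle(\Delta^2G)v,v\rangle$ and is bounded by $C\|u\|_{H^k}^2$. Gr\"onwall's lemma gives the estimate up to time $T_0$. We then repeat the argument on consecutive intervals of length $T_0$.
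\end{proof}

\subsection{Elliptic coefficients}\label{sec:ell}

\begin{prop}\label{prop:schauder}
Let $b=0$ and $a\in L^\infty([0,T];C^N_b)$ for all $N$, with $K^{-1}I\leq a\leq KI$. Suppose that
\[
|A_{s,t}(x)-A_{s,t}(y)|\leq K|t-s|^\gamma|x-y|^\eta,\qquad\gamma,\eta\in(0,1),\quad\vartheta:=\gamma+\eta/2-1>0 .
\]
For $f\in C_c^\infty$, the bounded solution of $\partial_tu=\cL_tu$, $u_0=f$, satisfies
\[
\sup_{t\leq T}\|u_t\|_{C^2_b}\leq C(d,\gamma,\eta,T,K)\|f\|_{C^3_b}.
\]
\end{prop}

\begin{proof}
The solution is Lipschitz in time with values in every $C^N_b$, and $\|u_t\|_\infty\leq\|f\|_\infty$. Fix $\alpha\in(0,\vartheta)$ and let $M=\sup_t\|u_t\|_{2+\alpha}<\infty$. The equation gives $\|u_{s,t}\|_\infty\lesssim M|t-s|$, so by interpolation
\begin{equation}\label{eq:timereg}
\|\nabla^2u_{s,t}\|_\infty\lesssim M|t-s|^{\alpha/(2+\alpha)} .
\end{equation}

Fix $(t,x)$ and an annular Littlewood--Paley block $\Delta_j$, $j\geq0$, and put $\ell=2^{-j}$. Let $g_r$ be the centred Gaussian density with covariance $A_{r,t}(x)$, and $k_r=\Delta_jg_r$. Duhamel's formula with coefficients frozen at $x$ reads
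\[
\Delta_ju_t(x)=g_0*\Delta_jf(x)+\frac12\int_0^t\!\!\int k_r(x-y)\,\big(a(r,y)-a(r,x)\big):\nabla^2u_r(y)\dd y\dd r .
\]
The first term is $O(\ell^3\|f\|_{C^3_b})$. Rescaling the Fourier transform of $k_r$ to the unit annulus and using ellipticity, we find
\[
\int\big(|k_r(y)|+\ell^2|\partial_rk_r(y)|\big)(1+|y|/\ell)\dd y\lesssim e^{-c(t-r)/\ell^2}.
\]

Let $h=\ell^{2+\vartheta}$ and divide $[0,t]$ at the points $t-ih$, $i\in\mathbb N$. On each subinterval, freeze $k_r$ and $\nabla^2u_r$ at the right endpoint. By \eqref{eq:timereg} and the boundedness of $a$, the total error is at most
\[
CM\ell^2\big(h/\ell^2+h^{\alpha/(2+\alpha)}\big).
\]
After freezing, only increments of $A$ appear, and the remaining sum is at most
\[
CM\,(\ell^2/h)\,h^\gamma\ell^\eta=CM\ell^{2+2\vartheta-(1-\gamma)\vartheta}\leq CM\ell^{2+\vartheta}.
\]
Put $\alpha'=\alpha(2+\vartheta)/(2+\alpha)$, so that $\alpha<\alpha'<\vartheta<1$. We have shown that $\|\Delta_ju_t\|_\infty\lesssim\ell^{2+\alpha'}(\|f\|_{C^3_b}+M)$. Therefore $\sup_t\|u_t\|_{2+\alpha'}\lesssim\|f\|_{C^3_b}+M$. Interpolating $M$ between this norm and $\|u\|_\infty$ allows us to absorb it.
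\end{proof}

\subsection{Approximate solutions along fractional Brownian motion}\label{sec:approx}

Here we work under the assumptions of Theorem~\ref{thm:fbm}. Since \eqref{eq:subcritical} is strict, we may assume that $p,q<\infty$. Let
\[
g=|b|+|\sigma|^2,\qquad N(r)=\|g(r,\cdot)\|_{\tL^p},\qquad\mu=\delta d/p .
\]
For real $\alpha,\beta<1-1/q$, H\"older's inequality gives
\begin{equation}\label{eq:beta}
\int_s^t(t-r)^{-\alpha}(r-s)^{-\beta}N(r)\dd r\lesssim(t-s)^{1-1/q-\alpha-\beta}.
\end{equation}
The exponent $2\delta+\mu=1-1/q-\kappa$ is allowed here. Define
\[
(b^\eps,\sigma^\eps)(r,\cdot)=\one_{\{N(r)\leq1/\eps\}}\,\rho^\eps*(b,\sigma)(r,\cdot),\qquad a^\eps=\sigma^\eps(\sigma^\eps)^\top .
\]
These functions are bounded together with all their spatial derivatives. By Jensen's inequality, $|b^\eps_r|+|\sigma^\eps_r|^2$ has $\tL^p$ norm at most $N(r)$. For almost every $r$ we have $b^\eps_r\to b_r$ in $L^p_{loc}$ and $\sigma^\eps_r\to\sigma_r$ in $L^{2p}_{loc}$. Set
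\[
\cL^\eps_r=\tfrac12a^\eps(r,x+W_r):\nabla^2+b^\eps(r,x+W_r)\cdot\nabla .
\]

\begin{lem}\label{lem:expansion}
Let $\Phi$ be admissible at time $t$. For $r\leq t$ define $U_0(r)=\Phi^W$ and $U_j(r)=\int_r^t\cL^\eps_vU_{j-1}(v)\dd v$. Then, for $r<t$, $|\alpha|\leq2$ and $\cF_r$-measurable $y$,
\[
|\EE_r\,\partial^\alpha U_j(r,y)|\lesssim_j(t-r)^{j\kappa-2\delta},
\]
uniformly in $\Phi$ and $\eps$.
\end{lem}

\begin{proof}
The field $U_j(r)$ is the integral of $\cL^\eps_{t_1}\cdots\cL^\eps_{t_j}\Phi^W$ over $r=t_0<t_1<\dots<t_j<t$. By Lemma~\ref{lem:ibp}, the left hand side is bounded by a multiple of
\[
\int_{r<t_1<\dots<t_j<t}(t-t_j)^{-2\delta}\prod_{i=1}^j(t_i-t_{i-1})^{-2\delta-\mu}N(t_i)\dd t_1\cdots\dd t_j .
\]
Integrate in the order $t_j,\dots,t_1$. By \eqref{eq:beta}, each integration raises the exponent by $\kappa$.
\end{proof}

\section{Regularisation of It\^o SDEs}\label{sec:sde}

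\subsection{A priori estimates and local comparison}

We keep the setting of Section~\ref{sec:approx}. A \emph{solution on $[s,T]$} is a weak solution started at time $s$ from an $\cF_s$-measurable value of $\theta_s=X_s-W_s$.

We shall use the following elementary fact. Suppose that a finite measure $\nu\geq0$ satisfies $\int f\dd\nu\leq C\|f\|_{\tL^p}$ for all $f\in C_c^\infty$. By duality $\nu$ has a density, whose $L^{p'}$ norms over the unit lattice cubes are summable. Consequently the bound extends to all Borel $f\geq0$. Moreover $\int|f_i|\dd\nu\to0$ whenever $(f_i)$ is bounded in $\tL^p$ and tends to $0$ in $L^p_{loc}$.

\begin{lem}\label{lem:krylov}
Every solution on $[s,T]$, with coefficients $(b,\sigma)$ or $(b^\eps,\sigma^\eps)$, satisfies
\begin{equation}\label{eq:krylov}
\EE_sf(X_t)\lesssim(t-s)^{-\mu}\|f\|_{\tL^p}\qquad\text{for all }t>s\text{ and Borel }f\geq0 .
\end{equation}
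\end{lem}

\begin{proof}
Only the bound $N$ on the coefficients is used, so we treat $(b,\sigma)$. Let $\EE'$ denote expectation conditioned on an arbitrary event of $\cF_s$ with positive probability. Let $\tau$ be the first time at which $\int_s^\cdot g(r,X_r)\dd r$ reaches a level $R$, with $\tau=\infty$ if it never does. Then $e(r):=\EE'[\one_{\{r<\tau\}}g(r,X_r)]$ is integrable.

For $f\in C_c^\infty$, apply It\^o's formula to $r\mapsto f(\theta_{r\wedge\tau}+W_t)$, condition the integrand on $\cF_r$, and use \eqref{eq:heat}. This gives
\[
\EE'f(\theta_{t\wedge\tau}+W_t)\lesssim\phi(t)\|f\|_{\tL^p},\qquad\phi(t):=(t-s)^{-\mu}+\int_s^t(t-r)^{-2\delta-\mu}e(r)\dd r .
\]
The function $\phi$ is finite almost everywhere, and where it is finite the bound extends to Borel $f\geq0$. The choice $f=g(t,\cdot)$ yields $e\lesssim N\phi$ almost everywhere.

Insert this into the definition of $\phi$ and use \eqref{eq:beta}. By induction on $j$,
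\[
\phi(t)\lesssim_j(t-s)^{-\mu}+\int_s^t(t-r)^{j\kappa-2\delta-\mu}e(r)\dd r .
\]
For large $j$ the kernel is bounded, so $e(t)\lesssim N(t)\big((t-s)^{-\mu}+\int_s^te\big)$. By Gr\"onwall's lemma $\int_s^Te\lesssim1$, and hence $\phi(t)\lesssim(t-s)^{-\mu}$ for every $t$. The constants depend neither on $R$ nor on the conditioning event. Letting $R\to\infty$ proves \eqref{eq:krylov}.
\end{proof}

The next lemma is the key step. Up to a term which vanishes as $\eps\to0$, the true and the mollified dynamics agree over a short interval to arbitrarily high order, uniformly over bounded functionals of the future.

\begin{lem}\label{lem:local}
Let $X=\theta+W$ be a weak solution of \eqref{eq:sde} and let $s<t$. Let $\bar\theta+W$ be the solution on $[s,T]$ with coefficients $(b^\eps,\sigma^\eps)$, driven by the same $(B,W)$, with $\bar\theta_s=\theta_s$. For every integer $J\geq1$, every $\Phi$ admissible at time $t$ and every $\cF_s$-measurable $\Pi$ with $|\Pi|\leq1$,
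\[
\big|\EE\,\Pi\,\big(\Phi^W(\theta_t)-\Phi^W(\bar\theta_t)\big)\big|\lesssim_J(t-s)^{J\kappa}+D^\eps(s,t),
\]
where
\[
D^\eps(s,t)=\int_s^t(t-r)^{-2\delta}\,\EE\big[(|a-a^\eps|+|b-b^\eps|)(r,X_r)\big]\dd r .
\]
The constant is independent of $\Phi$, $\Pi$, $s$, $t$ and $\eps$. For fixed $s<t$, $D^\eps(s,t)\to0$ as $\eps\to0$.
\end{lem}

\begin{proof}
Let $U=U_0+\dots+U_{J-1}$, with $U_j$ as in Lemma~\ref{lem:expansion}. Then $U(t)=\Phi^W$ and $(\partial_r+\cL^\eps_r)U=\cL^\eps_rU_{J-1}$. Let $\cL_r$ be the generator with the original coefficients. It\^o's formula in the filtration $(\cG_r)$ gives
\[
\EE\,\Pi\big(\Phi^W(\theta_t)-U(s,\theta_s)\big)=\int_s^t\EE\,\Pi\,\big[(\cL_r-\cL^\eps_r)U+\cL^\eps_rU_{J-1}\big](r,\theta_r)\dd r .
\]
The stochastic integral is a true martingale, because $\nabla U$ is bounded for fixed $\eps$ and $\Phi$, and $\EE\int_0^Tg(r,X_r)\dd r<\infty$ by \eqref{eq:krylov}.

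The coefficients of the outermost operators are evaluated at $(r,X_r)$, so they are $\cF_r$-measurable. Condition on $\cF_r$, and apply Lemma~\ref{lem:expansion} and then \eqref{eq:krylov}. The right hand side is bounded in absolute value by a multiple of
\[
D^\eps(s,t)+\int_s^t(t-r)^{(J-1)\kappa-2\delta}(r-s)^{-\mu}N(r)\dd r\lesssim D^\eps(s,t)+(t-s)^{J\kappa}.
\]
The same computation applies to $\bar\theta$, without the term $D^\eps$. Since $\bar\theta_s=\theta_s$, subtracting the two identities proves the estimate.

For almost every $r$, the expectation in $D^\eps$ tends to zero, by \eqref{eq:krylov} and the fact recalled before Lemma~\ref{lem:krylov}. It is bounded by $Cr^{-\mu}N(r)$, so dominated convergence applies.
\end{proof}

For deterministic $w$ we use the following form of the usual duality argument.

\begin{lem}\label{lem:duality}
Consider a class of continuous adapted processes $\theta$ with the same starting point. Suppose that for each $t\leq T$ and $f\in C_c^\infty$ there are deterministic continuous functions $u^\eps$, with $u^\eps_t=f$ and $|u^\eps|\leq\|f\|_\infty$, which have the following property. For every $\theta$ in the class, $u^\eps_r(\theta_r)$ is the sum of a local martingale and a continuous adapted process $R^\eps_r$, where $\sup_{r\leq t}|R^\eps_r|\to0$ in probability. Then $u^\eps_s(\theta_s)\to\EE_sf(\theta_t)$ in $L^1(\Omega)$ for $s\leq t$, and all processes in the class have the same law.
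\end{lem}

\begin{proof}
Let $\tau=t\wedge\inf\{r\geq s:|R^\eps_{s,r}|\geq1\}$. The increments of the local martingale are bounded on $[s,\tau]$, and $\tau=t$ unless $\sup_r|R^\eps_{s,r}|\geq1$. By optional stopping,
\[
\EE\big|\EE_sf(\theta_t)-u^\eps_s(\theta_s)\big|\leq(1+2\|f\|_\infty)\,\EE\big[1\wedge\sup_r|R^\eps_{s,r}|\big]\to0 .
\]
The finite-dimensional distributions are now determined by induction on the number of times.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:fbm}]
Let $X^\eps$ be the strong solution with coefficients $(b^\eps,\sigma^\eps)$ started at $x_0$. Its law does not depend on the probability space.

\emph{Step 1: Existence.} We follow Krylov's compactness argument \cite[Section 2.6]{Krylov}. By \eqref{eq:krylov} and \eqref{eq:beta}, the increasing process $\Lambda^\eps=\int_0^\cdot(|b^\eps|+|\sigma^\eps|^2)(r,X^\eps_r)\dd r$ satisfies $\EE_s\Lambda^\eps_{s,t}\lesssim(t-s)^{\kappa+2\delta}$. Writing its powers as iterated integrals, we get $\EE(\Lambda^\eps_{s,t})^l\lesssim_l(t-s)^{l(\kappa+2\delta)}$ for all $l\in\mathbb N$. By the Burkholder--Davis--Gundy inequality and Kolmogorov's criterion, the laws of $X^\eps$ are tight.

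By Skorokhod's theorem there are copies $(X^\eps,B^\eps,Z^\eps,W^\eps)$ which, along a subsequence, converge uniformly almost surely to some $(X,B,Z,W)$. The pair $(B,Z)$ is a Brownian motion for the filtration of the limit, and $W$ is the fBm built from $Z$. The bound \eqref{eq:krylov} with $s=0$ passes to $X$.

For fixed $R$ and $\eps'$, this bound gives
\[
\EE\int_0^T\one_{\{|X^\eps_r|\leq R\}}|\sigma^\eps-\sigma^{\eps'}|^2(r,X^\eps_r)\dd r\lesssim\int_0^Tr^{-\mu}\|\sigma^\eps_r-\sigma^{\eps'}_r\|_{L^{2p}(|x|\leq R)}^2\dd r ,
\]
and likewise with $(\sigma,X)$ in place of $(\sigma^\eps,X^\eps)$. The right hand sides vanish as $\eps,\eps'\to0$, while $\sigma^{\eps'}$ is Lipschitz in space. It follows that $\sigma^\eps(\cdot,X^\eps)\to\sigma(\cdot,X)$ in $L^2(0,T)$ in probability. In the same way the drifts converge in $L^1(0,T)$. Hence the stochastic and Lebesgue integrals converge in probability, and $X$ is a weak solution.

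\emph{Step 2: The law of $X$ is unique.} Let $X=\theta+W$ be any weak solution. Take a partition $0=t_0<\dots<t_L=T$ and functions $f_0,\dots,f_L\in C_b^\infty$ bounded by one. For $z\in C([t_j,T];\RR^d)$ let $Y$ solve
\[
Y_r=z_r+\int_{t_j}^rb^\eps(v,Y_v)\dd v+\int_{t_j}^r\sigma^\eps(v,Y_v)\dd B_v,
\]
and put $\Phi_j(z)=\EE\prod_{i\geq j}f_i(Y_{t_i})$. Solutions of SDEs with smooth coefficients depend smoothly on the initial point, so $\Phi_j$ is admissible at time $t_j$. Define
\[
\Pi_j=\prod_{i<j}f_i(X_{t_i}),\qquad\pi_j=\EE\big[\Pi_j\,\Phi_j^W(\theta_{t_j})\big].
\]
Then $\pi_L=\EE\prod_if_i(X_{t_i})$ and $\pi_0=\EE\prod_if_i(X^\eps_{t_i})$.

Let $\bar\theta$ be the mollified solution restarted from $\theta_{t_{j-1}}$ at time $t_{j-1}$. The increments of $B$ after a time $r$ are independent of $\cG_r$, so the flow property gives $\pi_{j-1}=\EE[\Pi_j\Phi_j^W(\bar\theta_{t_j})]$. Moreover $\Pi_j$ is $\cF_{t_{j-1}}$-measurable. Thus Lemma~\ref{lem:local} bounds each difference $\pi_j-\pi_{j-1}$, and
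\[
\limsup_{\eps\to0}\Big|\EE\prod_if_i(X_{t_i})-\EE\prod_if_i(X^\eps_{t_i})\Big|\lesssim_J\sum_j(t_j-t_{j-1})^{J\kappa}.
\]
Choose $J$ with $J\kappa>1$. Refining the partition, with $f_i\equiv1$ at the new points, leaves the left hand side unchanged and makes the right hand side arbitrarily small. So the finite-dimensional distributions of $X$ are the limits of those of $X^\eps$.

\emph{Step 3: The joint law is unique.} For deterministic step functions $\psi,\varphi$, let $\mathcal E$ be the stochastic exponential of $\int\psi\cdot\dd B+\int\varphi\cdot\dd Z$ at time $T$, and let $h_t=\int_0^tK_\delta(t,s)\varphi_s\dd s$. By Girsanov's theorem, under $\mathcal E\cdot\PP$ the process $X-h$ is a weak solution with coefficients $(b+\sigma\psi)(t,x+h_t)$ and $\sigma(t,x+h_t)$. These satisfy the assumptions of the theorem. By Step 2, $\EE[\mathcal E\,F(X)]$ is the same for all weak solutions, for every bounded measurable $F$. The variables $\mathcal E$ span a dense subspace of the square integrable functionals of $(B,Z)$, so the law of $(X,B,Z)$ is determined.
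\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:degenerate}]
Put $(A,V)=(T^wa,T^wb)$, so that $A_{s,t}\geq0$ for $s<t$. Extend both fields so that they are constant in time outside $[0,T]$. Mollify them in time and space, and add $\eps tI$ to the first. The resulting fields $(A^\eps,V^\eps)$ are bounded in $C^\gamma_tC^n_b$ and converge to $(A,V)$ in $C^{\gamma'}_tC^1_b$, for any fixed $\gamma'\in(3/4,\gamma)$. Let $\theta^\eps$ be the diffusion with the smooth bounded covariance $\partial_tA^\eps\geq\eps I$ and drift $\partial_tV^\eps$.

\emph{Step 1: Existence.} Let $Q^\eps$ be the $1/3$-H\"older seminorm of $\theta^\eps$. It has finite moments and controls the $3$-variation. By \eqref{eq:young} and the Burkholder--Davis--Gundy inequality,
\[
\|\theta^\eps_{s,t}\|_{L^l(\Omega)}\lesssim|t-s|^{\gamma/2}\big(1+\|Q^\eps\|_{L^l(\Omega)}^{3/4}\big).
\]
Since $\gamma/2>1/3$, Kolmogorov's criterion gives $\|Q^\eps\|_{L^l}\lesssim1+\|Q^\eps\|_{L^l}^{3/4}$ for large $l$. So all moments of $Q^\eps$ are bounded, uniformly in $\eps$ and in the initial time and point.

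Along a subsequence and on a suitable space, $(\theta^\eps,Q^\eps)$ converges almost surely. The Young integrals of $V^\eps$ and $A^\eps$ along $\theta^\eps$ then converge as well, and they are bounded in every $L^l(\Omega)$. The martingale identities pass to the limit, which therefore solves the averaged problem.

\emph{Step 2: The backward equation.} Fix $t$ and $f\in C_c^\infty$. Let $u^\eps_s(x)=\EE f(\theta^\eps_t)$, where $\theta^\eps$ starts from $(s,x)$. This function solves a uniformly parabolic backward equation with smooth coefficients, so Theorem~\ref{thm:energy} applies with $k=n-1$:
\begin{equation}\label{eq:uniform}
\sup_{\eps,s}\|u^\eps_s\|_{H^{n-1}}\lesssim\|f\|_{H^{n-1}} .
\end{equation}
As $n-1>2+d/2$, the functions $u^\eps_s$ are bounded in $C^{2+\alpha}_x$ for some $\alpha>0$. For $s<r\leq t$, the Markov property, Taylor's formula, \eqref{eq:young} and Step 1 give
\[
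|u^\eps_s(x)-u^\eps_r(x)|=|\EE u^\eps_r(\theta^\eps_r)-u^\eps_r(x)|\lesssim|\EE\theta^\eps_{s,r}|+\EE|\theta^\eps_{s,r}|^2\lesssim|r-s|^\gamma .
\]
By interpolation, $\nabla u^\eps$ is $\gamma/2$-H\"older in time uniformly in $\eps$, and the family $\nabla^2u^\eps$ is equicontinuous in $(s,x)$.

\emph{Step 3: Uniqueness.} Let $\theta$ be any solution, started at time $0$ for simplicity. It is the sum of a continuous local martingale and a $\gamma$-H\"older process. It\^o's formula holds for such sums, with a Young integral against the H\"older part \cite{Follmer}. Using the backward equation, we find that $u^\eps_r(\theta_r)$ is a local martingale plus
\[
R^\eps_r=\int_0^r\nabla u^\eps_v(\theta_v)\cdot\dd\Upsilon^\eps_v+\frac12\int_0^r\nabla^2u^\eps_v(\theta_v):\dd\Theta^\eps_v,
\]
where $\Upsilon^\eps=\int_0^\cdot(V-V^\eps)(\dd v,\theta_v)$ and $\Theta^\eps=\int_0^\cdot(A-A^\eps)(\dd v,\theta_v)$. By \eqref{eq:young}, both of these tend to zero in $C^{\gamma'}_t$ almost surely.

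The first integrand has $3$-variation bounded in $\eps$, so the first integral tends to zero uniformly by Young's estimate. The path $\Theta^\eps$ is the difference of two nondecreasing matrix-valued paths whose terminal values are bounded in $\eps$. Its total variation is therefore bounded in $\eps$. The second integrands are bounded and equicontinuous. Freezing them on a fine partition shows that the second integral also tends to zero uniformly.

Lemma~\ref{lem:duality} now gives uniqueness in law. Applied from an arbitrary $(s,x)$, it shows that $u^\eps_s(x)\to P_{s,t}f(x)$. Hence $\EE_sf(\theta_t)=P_{s,t}f(\theta_s)$, which is the Markov property. The bound on $P_{s,t}$ follows from \eqref{eq:uniform}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:elliptic}]
The equation for $\theta=X-w$ has bounded measurable coefficients and the uniformly elliptic covariance $\tilde a(t,x)=a(t,x+w_t)$. Existence is therefore Krylov's theorem \cite[Section 2.6]{Krylov}.

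For uniqueness, Girsanov's theorem and localisation \cite[Sections 6.4 and 6.6]{SV} allow us to take $b=0$ and to replace $\tilde a$ by $\chi\tilde a+(1-\chi)I$, where $\chi\in C_c^\infty$ and $0\leq\chi\leq1$. The time integral of this matrix satisfies the H\"older bound in \eqref{eq:cond-ell} globally. The matrices $\tilde a^\eps=\rho^\eps*\tilde a$ then satisfy the assumptions of Proposition~\ref{prop:schauder} with a common constant. So the solutions $u^\eps$ of the corresponding backward equations, with terminal value $f\in C_c^\infty$, are bounded in $C^2_b$.

By It\^o's formula, $u^\eps_r(\theta_r)$ is a martingale plus a remainder $R^\eps$. Krylov's estimate for nondegenerate It\^o processes \cite[Section 2.3]{Krylov} gives
\[
\EE\sup_r|R^\eps_r|\lesssim\EE\int_0^T|\tilde a-\tilde a^\eps|(r,\theta_r)\dd r\lesssim\|\tilde a-\tilde a^\eps\|_{L^{d+1}([0,T]\times\RR^d)}\to0 ,
\]
and Lemma~\ref{lem:duality} applies.

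The last assertion is a known averaging estimate \cite{CG,Le,GG1}; we recall the short argument. Let $Y=T^Wa(x)-T^Wa(y)$. Gaussian smoothing gives $|\EE_uY_{u,v}|\lesssim|x-y|\,|v-u|^{1-\delta}$. Let $\Sigma_j$ be the sum of $\EE_uY_{u,v}$ over the $2^j$ dyadic subintervals $[u,v]$ of $[s,t]$. Since $a$ is bounded, $\Sigma_j\to Y_{s,t}$ in $L^2(\Omega)$. Moreover $\Sigma_{j+1}-\Sigma_j$ is a sum of $2^j$ martingale differences, each bounded by $C|x-y|(2^{-j}|t-s|)^{1-\delta}$. As $1-\delta>1/2$, Burkholder's inequality gives
\[
\|Y_{s,t}\|_{L^l(\Omega)}\lesssim_l|x-y|\,|t-s|^{1-\delta}\qquad\text{for all }l<\infty .
\]
By Kolmogorov's criterion, almost surely $T^Wa\in C^\gamma_tC^\eta_{x,loc}$ for all $\gamma<1-\delta$ and $\eta<1$. This implies \eqref{eq:cond-ell}.
\end{proof}

\section{Optimality of the results}\label{sec:counter}

\subsection{Perturbations of Hurst parameter at least one half}

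For $\delta=1/2$ we only restate Nadirashvili's theorem. For $\delta>1/2$ we perturb the classical planar martingale with deterministic modulus, built from circular Brownian motion as in \cite{ES}.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $\delta=1/2$ and $d\geq3$. By \cite{Nad} there is a bounded, measurable, uniformly elliptic $\hat a(x)$ whose martingale problem has two distinct solutions from the same point. After a linear time change we may assume that $\hat a\geq2I$ and that the two laws differ on $[0,T]$. Put $\sigma=(\hat a-I)^{1/2}$. The $d\times2d$ matrix $(\sigma,I)$ is a square root of $\hat a$. By martingale representation, both solutions are weak solutions of $\dd X=\sigma(X)\dd B+\dd W$.

Let now $\delta>1/2$. It suffices to treat $d=2$, $m=1$ and $x_0=0$. Identify $\RR^2$ with $\mathbb C$, let $P$ be the projection onto the closed disc of radius $2$, and set
\[
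\sigma(t,x)=i\,P(x/\sqrt t\,),\qquad t>0 .
\]
Let $\zeta$ be uniform on the unit circle and independent of $(B,Z)$, and define
\[
E_t=\sqrt t\;\zeta\exp\Big(-i\int_t^Ts^{-1/2}\dd B_s\Big),\qquad t\in(0,T].
\]
For each $t$, the variable $E_t$ is independent of $(B,Z)$. Together with $B|_{[0,t]}$, it determines $E|_{(0,t]}$. Hence $(B,Z)$ is a Brownian motion for the filtration generated by $(B,Z,E)$. It\^o's formula gives $\dd E_t=it^{-1/2}E_t\dd B_t$.

Since $\delta>1/2$, the integral of $1/E$ against $W$ is a Young integral away from $t=0$. By scaling,
\[
\EE\sup_{t\in[s,2s]}\Big|\int_s^tE_r^{-1}\dd W_r\Big|\lesssim s^{\delta-1/2}.
\]
Summing over dyadic $s$ shows that $Y_t=\int_0^tE_r^{-1}\dd W_r$ is a continuous adapted process with $Y_0=0$.

For $R\in[0,1]$ put $X_t=E_t(R+Y_t)$ and $X_0=0$. The product rule gives $\dd X_t=it^{-1/2}X_t\dd B_t+\dd W_t$ on $(0,T]$, and $|X_t|/\sqrt t=|R+Y_t|$. So $X$ solves \eqref{eq:sde} up to the first time $\tau$ at which $|R+Y|=2$, and $\tau>0$ almost surely. For $t\geq\tau$ the coefficient $\sigma$ is Lipschitz in space, with constant $\tau^{-1/2}$. We may thus redefine $X$ after $\tau$ so that it is a solution on $[0,T]$. As $|X_t|/\sqrt t\to R$ almost surely when $t\downarrow0$, different values of $R$ give mutually singular laws.
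\end{proof}

\subsection{Absence of strong solutions}

The following example is a vector-valued version of Barlow's \cite{Barlow}. It is insensitive to $w$, because $w$ cancels in the difference of two solutions.

\begin{proof}[Proof of Proposition~\ref{prop:nostrong}]
By Assouad's embedding theorem \cite{Assouad}, there are $m$ and a $1$-periodic map $\psi:\RR\to\RR^{m-1}$ with $|\psi|\leq1/2$, such that $|\psi(x)-\psi(y)|$ is comparable to $|x-y|^{1/3}$ for $|x-y|\leq1/2$. Let $\sigma=(\psi,\sqrt{1-|\psi|^2})$.

Suppose that $X=F(B)$ is a solution adapted to $B$. Let $B'$ be an independent copy of $B$. For $\lambda\in[1/2,1)$ set $X^\lambda=F(\lambda B+\sqrt{1-\lambda^2}B')$. Then $D=X-X^\lambda$ is a martingale with $D_0=0$ and
\[
\dd\langle D\rangle_t=\big(2(1-\lambda)+\lambda|\sigma(X_t)-\sigma(X^\lambda_t)|^2\big)\dd t\leq4\dd t .
\]
Its local times satisfy $\EE L^z_T\leq\EE|D_T|\leq2\sqrt T$. For $r\leq1/2$, the occupation formula gives
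\[
\EE\int_0^T\one_{\{|D_t|\leq r\}}\dd t\leq\int_{-r}^r\frac{\EE L^z_T}{2(1-\lambda)+c|z|^{2/3}}\dd z\lesssim r^{1/3},
\]
uniformly in $\lambda$. On the other hand, the Wiener chaos expansion of $X_t$ shows that $D_t\to0$ in $L^2(\Omega)$ as $\lambda\to1$. So the left hand side tends to $T$, a contradiction for small $r$. In the fBm case the same argument applies to $X=F(B,Z)$, with $Z$ left unchanged.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

For Brownian drivers, an additive perturbation acts on the covariance $a$ rather than on $\sigma$. It restores wellposedness in law without any continuity or ellipticity, and it does not in general restore strong solvability. Three questions are not answered here.

First, for degenerate $\sigma$ there is a gap between Theorem~\ref{thm:fbm} and Corollary~\ref{cor:universal}. The former covers all $\delta<1/2$, among solutions which do not anticipate $W$. The latter gives uniqueness for each fixed typical path, but only for small $\delta$, and its constants are not optimised. Theorem~\ref{thm:elliptic} closes this gap for elliptic coefficients. We do not know whether, for a given bounded degenerate $\sigma$, uniqueness holds along almost every path for all $\delta<1/2$.

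Second, we have not treated fBm drivers $\beta$ of parameter $H<1/2$. The obstruction \eqref{eq:nogo} persists there. Indeed, the Sobolev embedding $\dot H^{1/2-H}(\RR)\subset L^{1/H}(\RR)$ gives $\EE|\int_0^te^{i\xi\cdot w_r}\dd\beta_r|^2\gtrsim t^{2H}$, uniformly in $\xi$, whenever this Wiener integral is defined. So $\Gamma^w$ cannot gain Sobolev regularity in mean square for any $H\leq1/2$.

Third, Theorem~\ref{thm:fbm} assigns a unique law to every SDE with bounded measurable coefficients perturbed by $\eps W$. The selection problem of \cite{Flandoli}, which motivated \cite{GH}, can therefore be posed for all such equations. It would be interesting to identify the limits as $\eps\to0$, already for the examples of Girsanov and Nadirashvili.

\end{document}
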